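\documentclass[reqno,10pt]{amsart}
\usepackage{amssymb,mathtools}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks,allcolors=blue]{hyperref}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\BB}{\mathbb{B}}
\newcommand{\G}{\Gamma}
\newcommand{\nG}{\nabla_\Gamma}
\newcommand{\nM}{\nabla_M}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\eps}{\varepsilon}
\newcommand{\bA}{\mathbf{A}}
\newcommand{\bB}{\mathbf{B}}
\newcommand{\bE}{\mathbf{E}}
\newcommand{\bI}{\mathbf{I}}
\newcommand{\bP}{\mathbf{P}}
\newcommand{\bQ}{\mathbf{Q}}
\newcommand{\bU}{\mathbf{U}}
\newcommand{\bW}{\mathbf{W}}
\newcommand{\bX}{\mathbf{X}}
\newcommand{\bc}{\mathbf{c}}
\newcommand{\be}{\mathbf{e}}
\newcommand{\bv}{\mathbf{v}}
\newcommand{\bw}{\mathbf{w}}
\newcommand{\Gr}{\mathcal{G}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}

\theoremstyle{plain}
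\newtheorem{thm}{Theorem}[section]
\newtheorem{proposition}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{corollary}[thm]{Corollary}
\newtheorem{definition}[thm]{Definition}
\newtheorem{remark}[thm]{Remark}

\begin{document}

\title[Bi-Lipschitz parametrizations at the critical exponent]{Bi-Lipschitz parametrizations at the critical Sobolev exponent: The theorem of Toro and M\"uller--\v{S}ver\'ak in every dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{53C42, 53A07, 46E35, 30C65, 58A14}
\keywords{Bi-Lipschitz parametrization, total curvature, Helmholtz--Weyl decomposition, moving frames, nearly umbilical hypersurfaces, quasiconformal Jacobian problem}

\begin{abstract}
Toro and M\"uller--\v{S}ver\'ak proved that a surface whose second fundamental form $\bA$ is small in $L^2$ has a bi-Lipschitz parametrization. We prove the corresponding statement in every dimension $d\ge2$ and every codimension, assuming only that the scale-invariant norm $\|\bA\|_{L^d}$ is small. The parametrization is of class $W^{2,d}$, and its bi-Lipschitz constant $1+C\|\bA\|_{L^d}^2$ is of optimal order. In particular, the graph of every $W^{2,d}$ function of $d$ variables is a Lipschitz manifold. The proof treats tangent vector fields through their ambient components, and obtains the coordinates as the potentials in a Helmholtz--Weyl decomposition of a tangent frame with bounded remainder. As an application, we extend the De Lellis--M\"uller inequality for nearly umbilical surfaces to all dimensions at the critical exponent, without convexity or a-priori bounds. We finally show that $e^{du}$ is comparable to a quasiconformal Jacobian whenever $u$ lies in a critical Sobolev space on $\R^d$, which Bonk, Heinonen and Saksman had proved for $d=2$.
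\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $\G$ be a smooth connected manifold of dimension $d\ge2$ without boundary, and let $\bX:\G\to\R^N$ be a smooth immersion with second fundamental form $\bA$. The total curvature $\int_\G|\bA|^d$ is invariant under dilations, and it just fails to control the oscillation of the tangent plane. We study three problems posed at this critical level of regularity.

\begin{enumerate}
\item[(\textbf{P})] \emph{\textbf{P}arametrization.} If $\int_\G|\bA|^d$ is small, does $\G$ admit bi-Lipschitz coordinates with a universal constant?
\item[(\textbf{U})] \emph{\textbf{U}mbilicity.} If $\G$ is a closed hypersurface, does the $L^d$ norm of the trace-free part of $\bA$ control the $L^d$ distance from $\bA$ to a constant multiple of the metric?
\item[(\textbf{J})] \emph{\textbf{J}acobians.} If $u$ belongs to a critical Sobolev space on $\R^d$, such as $W^{1,d}$, is $e^{du}$ comparable to the Jacobian of a quasiconformal map?
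\end{enumerate}

For $d=2$ the three answers are known to be positive \cite{Toro94,MS95,DLM05,BHS04}, by arguments specific to that dimension. To our knowledge all three have remained open for $d\ge3$. Our main goal is to settle (\textbf{P}). The solution yields (\textbf{U}), and the same principle yields (\textbf{J}).

Our method resembles the approach of Benavides, Nochetto and Shakipov \cite{BNS25} to vector-valued equations on hypersurfaces. They regard a tangent field as a list of scalar functions, its ambient components, and exploit the fact that the componentwise and covariant gradients differ only by a zeroth-order curvature term. Together with a Helmholtz--Weyl decomposition, which splits off a gradient, this reduces vector problems to scalar ones. In \cite{BNS25} the manifold is of class $C^2$ and the regularity of the fields is in question. We work in the opposite direction: we first construct good tangent fields, and then read off good coordinates from their gradient parts.

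\subsubsection*{Preliminary notations}
We endow $\G$ with the induced metric. Its distance is $\dist$, its open balls are $D(x,r)$, and $|U|$ is the volume of $U\subset\G$. When a base point $x_0$ is fixed we write $D_r:=D(x_0,r)$. Open balls of $\R^d$ are denoted by $\BB(a,r)$, and $\BB_r:=\BB(0,r)$. The norm of $L^p(U)$ is $\|\cdot\|_{p;U}$, and $(u)_{x,r}$ is the mean of $u$ over $D(x,r)$. Unless stated otherwise, $C$ is a constant that depends only on $d$, $N$ and the Lebesgue exponents involved, and $a\lesssim b$ means $a\le Cb$.

\subsection{Background}

\subsubsection*{Parametrizations}
A bound for $\bA$ in $L^p$ with $p>d$ makes $\G$ a union of $C^{1,\alpha}$ graphs of controlled size. This is the basis of the compactness theorems of Langer \cite{Langer85} and Breuning \cite{Breuning15}. For $p=d$ graph coordinates are no longer bi-Lipschitz: the function $x_1\log\log(1/|x|)$ is of class $W^{2,d}$ near the origin and has unbounded gradient. Semmes \cite{Semmes91} constructed bi-H\"older parametrizations for the larger class of chord-arc hypersurfaces with small constant.

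For $d=2$, Toro \cite{Toro94} proved that graphs of $W^{2,2}$ functions, and more generally limits of surfaces with small $\int|\bA|^2$, have bi-Lipschitz parametrizations. M\"uller and \v{S}ver\'ak \cite{MS95} showed that conformal coordinates have this property, and H\'elein \cite{Helein02} gave a proof by moving frames. Intrinsic versions are due to Fu \cite{Fu98} and Bonk and Lang \cite{BL03}.

The results we know for $d\ge3$ need hypotheses that do not follow from $\bA\in L^d$. Toro \cite{Toro95} and David and Toro \cite{DT12} assume that the flatness is square summable over scales. This fails at the origin for the graph of $|x|(\log(1/|x|))^{-1/2}$, which is of class $W^{2,d}$ there when $d\ge3$. Heinonen and Keith \cite{HK11} obtain coordinates from a coframe whose exterior derivative is bounded. In even dimensions, Martino and Rivi\`ere \cite{MR25} construct harmonic coordinates when $\bA$ is small in $W^{d/2-1,2}$, which for $d\ge4$ is a proper subspace of $L^d$.

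\subsubsection*{Nearly umbilical hypersurfaces}
De Lellis and M\"uller \cite{DLM05} solved (\textbf{U}) for $d=2$, building on \cite{MS95}. In higher dimensions, $L^p$ versions of their inequality were obtained by Perez \cite{Perez11}, Gioffr\`e \cite{Gioffre16}, and De Rosa and Gioffr\`e \cite{DRG21}. These works treat either convex hypersurfaces or supercritical exponents $p>d$.

\subsubsection*{Quasiconformal Jacobians}
David and Semmes \cite{DS90} asked which weights on $\R^d$ are comparable to the Jacobian of a quasiconformal homeomorphism. For the weight $e^{du}$ this is the analogue of (\textbf{P}) for the conformal metric $e^{2u}|\dd x|^2$. Bonk, Heinonen and Saksman \cite{BHS04} solved (\textbf{J}) in the plane. In all dimensions they later treated the case where $u$ is the logarithmic potential of a small measure \cite{BHS08}.

\subsection{Statements of the main results}

The first result answers (\textbf{P}). It assumes neither embeddedness nor any bound on volume or topology.

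\begin{thm}[bi-Lipschitz parametrization]\label{thm:main}
Let $2\le d<N$. There exist $\eps_0,C>0$, depending only on $d$ and $N$, with the following properties.
\begin{enumerate}
\item[(i)] Suppose that $D(x_0,R)$ has compact closure and that $\eps:=\|\bA\|_{d;D(x_0,R)}\le\eps_0$. Then there is a diffeomorphism $\Phi$ from $\BB:=\BB_{R/40}$ onto an open set containing $D(x_0,R/80)$, with $\Phi(0)=x_0$, such that $f:=\bX\circ\Phi$ and $g:=(\nabla f)^T\nabla f$ satisfy
\begin{gather}
(1-C\eps^2)|a-b|\le|f(a)-f(b)|\le\dist(\Phi(a),\Phi(b))\le(1+C\eps^2)|a-b|,\qquad\forall a,b\in\BB,\label{eq:bilip}\\
\|g-\bI\|_{\infty;\BB}+\|\nabla g\|_{d;\BB}\le C\eps^2,\qquad\|\nabla^2f\|_{d;\BB}\le C\eps.\label{eq:sobolev}
\end{gather}
\item[(ii)] Suppose that $\G$ is complete and that $\eps:=\|\bA\|_{d;\G}\le\eps_0$. Then $\bX$ is a proper embedding, and there is a homeomorphism $\Phi:\R^d\to\G$ for which \eqref{eq:bilip} and \eqref{eq:sobolev} hold with $\BB=\R^d$.
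\end{enumerate}
\end{thm}

The estimates are uniform, so they pass to nonsmooth limits.

\begin{corollary}[graphs of $W^{2,d}$ functions]\label{cor:graphs}
If $u\in W^{2,d}_{\rm loc}(\R^d)$ is real-valued and $\eps:=\|\nabla^2u\|_{d;\R^d}\le\eps_0$, then there is a map $f\in W^{2,d}_{\rm loc}(\R^d;\R^{d+1})$ onto the graph of $u$ with bi-Lipschitz constant $1+C\eps^2$. If $\Omega\subset\R^d$ is open and $u\in W^{2,d}_{\rm loc}(\Omega)$ is arbitrary, then each point of the graph of $u$ has a neighborhood that admits a $W^{2,d}$ parametrization with bi-Lipschitz constant as close to $1$ as desired.
\end{corollary}

\begin{remark}[sharpness]
The exponent $d$ cannot be lowered. For $p<d$ and $\max\{0,2-d/p\}<\alpha<1$, the function $|x|^\alpha$ lies in $W^{2,p}_{\rm loc}$, and its graph has a cusp of density zero. The order $\eps^2$ in \eqref{eq:bilip} cannot be improved either. On the graph of $t\varphi$, with $\varphi$ a fixed bump function and $t$ small, $\eps$ is of order $t$ and the ratio of intrinsic to Euclidean distance reaches $1+ct^2$.
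\end{remark}

The proof of Theorem \ref{thm:main} has three steps. We suppose first that crude charts exist at some scale. By averaging the ambient components of the tangent projection, we construct an orthonormal tangent frame whose covariant gradient is $O(\eps^2)$ in $L^d$. We then write each frame vector as a gradient plus a remainder that is $O(\eps^2)$ in $L^\infty$. The usual Helmholtz--Weyl decomposition does not give this, because $W^{1,d}\not\subset L^\infty$. We therefore drop the requirement that the remainder be solenoidal, and use a theorem of Bourgain and Brezis \cite{BB07}, which is the one deep result that we quote. Finally, the potentials form a chart that is both better and larger than the crude ones, and this removes the initial supposition.

For a closed orientable hypersurface, let $\bB$ be the shape operator, $H:=\tr\bB$, and $\bB^\circ:=\bB-\frac Hd\bP$, where $\bP$ is the projection onto the tangent plane. The next result answers (\textbf{U}).

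\begin{thm}[nearly umbilical hypersurfaces]\label{thm:umbilic}
Let $d\ge3$. There is $C=C(d)$ such that every closed, connected, orientable hypersurface $\G$ immersed in $\R^{d+1}$ satisfies
\begin{equation}\label{eq:umbilic}
\min_{\lambda\in\R}\|\bB-\lambda\bP\|_{p;\G}\le C\|\bB^\circ\|_{p;\G}
\end{equation}
for $p=d$. Moreover, there is $\eps_1=\eps_1(d)>0$ such that, if $\|\bB^\circ\|_{d;\G}\le\eps_1$, then \eqref{eq:umbilic} holds for every $p\in(\frac d{d-1},\infty)$ with $C=C(d,p)$.
\end{thm}

Without a further hypothesis \eqref{eq:umbilic} fails for every $p<d$, as one sees by joining two spheres of different radii with a small neck.

To state the answer to (\textbf{J}), we use for $p\in(d,\infty)$ the seminorm of the critical space $W^{d/p,p}(\R^d)$,
\[
[u]_p:=\Big(\int_{\R^d}\int_{\R^d}\frac{|u(y)-u(z)|^p}{|y-z|^{2d}}\,\dd y\,\dd z\Big)^{1/p}.
\]

\begin{thm}[quasiconformal Jacobians]\label{thm:jacobian}
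Let $d\ge2$ and $p\in(d,\infty)$. There exist $\eps_2,C>0$, depending only on $d$ and $p$, such that for each $u\in L^1_{\rm loc}(\R^d)$ with $[u]_p\le\eps_2$ there is a quasiconformal homeomorphism $f$ of $\R^d$ with
\begin{equation}\label{eq:qc}
|\nabla f-e^u\bI|\le C[u]_p\,e^u\qquad\text{a.e.~in }\R^d.
\end{equation}
Consequently, suppose that $\nabla u\in L^d(\R^d)$, or that $u\in W^{d/p,p}(\R^d)$, or that $u$ lies in the Bessel potential space $H^{\alpha,d/\alpha}(\R^d)$ for some $\alpha\in(0,d)$. Then for every $K>1$ there are a $K$-quasiconformal homeomorphism $f$ of $\R^d$ and a constant $M$ such that $M^{-1}e^{du}\le\det\nabla f\le Me^{du}$ a.e.
\end{thm}

\subsubsection*{Summary of the main contributions}
We believe the following to be new for $d\ge3$.
\begin{itemize}
\item Bi-Lipschitz $W^{2,d}$ coordinates under the sole assumption that $\|\bA\|_{L^d}$ is small, with distortion of optimal order.
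\item The De Lellis--M\"uller inequality at the critical exponent, for arbitrary closed connected orientable hypersurfaces.
\item The solution of the quasiconformal Jacobian problem for exponentials of critical Sobolev functions.
\end{itemize}
We do not treat general chord-arc surfaces with small constant, for which the tangent plane is only small in BMO.

Section \ref{sec:prelim} fixes the calculus on $\G$ and the notion of chart. Section \ref{sec:frames} constructs the frame, and Section \ref{sec:helmholtz} the decomposition. Theorem \ref{thm:main} and Corollary \ref{cor:graphs} are proved in Section \ref{sec:param}, Theorem \ref{thm:umbilic} in Section \ref{sec:umbilic}, and Theorem \ref{thm:jacobian} in Section \ref{sec:jacobian}. Two Euclidean lemmas are deferred to the appendices.

\section{Preliminaries}\label{sec:prelim}

\subsection{Tangent fields and their ambient components}
We identify $T_x\G$ with a subspace of $\R^N$ and let $\bP(x)$ be the orthogonal projection onto it. Thus $\bP$ takes values in the compact manifold $\Gr\subset\R^{N\times N}$ of orthogonal projections of rank $d$. As in \cite{BNS25}, $\nM$ differentiates a vector or matrix field along $\G$ component by component. We have $|\nM\bP|=\sqrt2\,|\bA|$.

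A tangent field is a map $\bv:\G\to\R^N$ with $\bP\bv=\bv$, and its covariant gradient is $\nG\bv:=\bP\nM\bv$. For a scalar function $\phi$, the gradient $\nG\phi$ is a tangent field and $\nG^2\phi$ is the covariant Hessian. The Gauss formula reads
\begin{equation}\label{eq:gauss}
\nM\bv=\nG\bv+\bA(\cdot,\bv),\qquad\text{so that}\qquad|\nM\bv|\le|\nG\bv|+|\bA||\bv|.
\end{equation}
For a constant vector $\bc\in\R^N$ we have $\nG^2(\bc\cdot\bX)=\bc\cdot\bA$. Since $\bA$ takes normal values,
\begin{equation}\label{eq:linear}
\nG(\bc\cdot\bX)=\bP\bc,\qquad|\nG(\bP\bc)|\le|\bA|\,|\bc-\bP\bc|.
\end{equation}

If $F=(F^1,\dots,F^d)$ is a coordinate system, its Christoffel symbols are $\Lambda^k_{ij}=-\nG^2F^k(\partial_i,\partial_j)$. With $f:=\bX\circ F^{-1}$ and $g_{ij}:=\partial_if\cdot\partial_jf$, and summing over repeated indices,
\begin{equation}\label{eq:christoffel}
\partial_i\partial_jf=\Lambda_{ij}^k\partial_kf+\bA(\partial_i,\partial_j),\qquad\partial_kg_{ij}=g_{lj}\Lambda^l_{ki}+g_{il}\Lambda^l_{kj}.
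\end{equation}

\subsection{Charts and Sobolev inequalities on \texorpdfstring{$\G$}{the manifold}}

\begin{definition}[$r$-chart]\label{def:chart}
We say that $x\in\G$ has an $r$-chart if $D(x,r)$ has compact closure and there is a smooth map $F:D(x,r)\to\R^d$ with $F(x)=0$ such that
\[
\tfrac12\dist(y,z)\le|F(y)-F(z)|\le2\dist(y,z)\quad\forall y,z\in D(x,r),\qquad\|\nG^2F\|_{d;D(x,r)}\le1.
\]
\end{definition}

An $r$-chart restricts to a $\rho$-chart for $\rho<r$. The dilation $\bX\mapsto\lambda\bX$ turns $r$-charts into $\lambda r$-charts and preserves the $L^d$ norm of $\bA$. An $r$-chart is a diffeomorphism onto an open set, the singular values of its differential lie in $[\frac12,2]$, and
\begin{equation}\label{eq:inclusions}
\BB_{\rho/2}\subset F(D(x,\rho))\subset\BB_{2\rho},\qquad0<\rho\le r.
\end{equation}
Indeed, $F(D(x,\rho))\cap\BB_{\rho/2}$ is nonempty and open. It is also closed in $\BB_{\rho/2}$, by compactness and the bound $\dist(x,y)\le2|F(y)|$.

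\begin{lemma}[local geometry]\label{lem:local}
Suppose that $x$ has a $1$-chart and let $0<r\le1$. Then $r^d\lesssim|D(x,r)|\lesssim r^d$, and a $\rho$-separated subset of $D(x,r)$ has at most $C(1+r/\rho)^d$ points. If $r\le\frac14$ and $q,s\in[1,\infty)$ satisfy $\frac1s>\frac1q-\frac1d$, then every smooth function $u$ satisfies
\begin{equation}\label{eq:poincare}
r^{-d/s}\|u-(u)_{x,r}\|_{s;D(x,r)}\lesssim r^{1-d/q}\|\nG u\|_{q;D(x,4r)}.
\end{equation}
\end{lemma}

\begin{proof}
All assertions are transferred from $\R^d$ by the chart. For \eqref{eq:poincare} we apply the Sobolev--Poincar\'e inequality on $\BB_{2r}$, which contains $F(D(x,r))$ and is contained in $F(D(x,4r))$ by \eqref{eq:inclusions}.
\end{proof}

\begin{lemma}[chaining]\label{lem:chain}
Let $R\ge1$ and $s\in[1,\infty)$, and suppose that every point of $D_R$ has a $1$-chart. Then $|D_R|\le C(d,R)$. If a function $u$ and constants $c_x$ satisfy $\|u-c_x\|_{s;D(x,1/4)}\le\kappa$ for all $x\in D_R$, then
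\[
\|u-c_{x_0}\|_{s;D_R}\le C(d,s,R)\,\kappa.
\]
In particular, for $q$ and $s$ as in Lemma \ref{lem:local} and $\overline u:=(u)_{x_0,1/4}$,
\begin{equation}\label{eq:poincare-large}
\|u-\overline u\|_{s;D_R}\le C(d,q,s,R)\,\|\nG u\|_{q;D_{R+1}}.
\end{equation}
\end{lemma}

\begin{proof}
Let $\{x_k\}$ be a maximal $\frac18$-separated subset of $D_R$ containing $x_0$, so that the balls $D(x_k,\frac18)$ cover $D_R$. Call $x_k$ and $x_l$ adjacent if $D(x_k,\frac14)\cap D(x_l,\frac14)$ contains a ball $D(z,\frac1{16})$ with $z\in D_R$. By Lemma \ref{lem:local}, each $x_k$ is adjacent to at most $C$ points, and adjacent points satisfy $|c_{x_k}-c_{x_l}|\lesssim\kappa$.

Join $x_0$ to $x_k$ by a path of length less than $R$. Mark points along it at spacing at most $\frac1{16}$, and choose for each marked point some $x_l$ at distance less than $\frac18$. This gives a chain of adjacent points from $x_0$ to $x_k$ with at most $16R+1$ steps. Hence there are at most $C(d,R)$ points $x_k$, and $|c_{x_k}-c_{x_0}|\lesssim R\kappa$ for all of them. Summing over $k$ proves the assertions.
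\end{proof}

In Sections \ref{sec:frames}, \ref{sec:helmholtz} and \ref{sec:improve} we work under the hypothesis
\begin{equation}\label{H}\tag{H}
D_{200}\text{ has compact closure, each of its points has a $1$-chart, and }\|\bA\|_{d;D_{200}}\le\eps\le\eps_0,
\end{equation}
where $\eps_0=\eps_0(d,N)\le1$ will be decreased finitely many times.

\section{Tangent frames with small covariant gradient}\label{sec:frames}

We begin with a formal calculation. The curvature tensor of $\G$ is quadratic in $\bA$, so it is $O(\eps^2)$ in $L^{d/2}$. One therefore expects an orthonormal tangent frame $\be_1,\dots,\be_d$ with $\nG\be_i=O(\eps^2)$ in $L^d$. If we could write
\[
\be_i=\nG F^i+O(\eps^2)\qquad\text{uniformly},
\]
then the differential of $F=(F^1,\dots,F^d)$ would be an isometry up to an error $O(\eps^2)$. This section constructs the frame, and the next one constructs the functions $F^i$.

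Frames were used for this purpose in dimension two by H\'elein \cite{Helein02}. We do not need his Coulomb condition. Instead we use the observation of Schoen and Uhlenbeck \cite{SU83} that averages of a map with small critical energy stay close to the target, and we transport a constant frame from large scales to small ones.

\begin{proposition}[tangent frame]\label{prop:frame}
Assume \eqref{H}. There is a smooth map $\bE:D_{110}\to\R^{N\times d}$ with $\bE^T\bE=\bI$ and $\bE\bE^T=\bP$ such that
\[
\|\nG\bE\|_{d;D_{110}}\lesssim\eps^2.
\]
\end{proposition}

\begin{proof}
\textbf{Step 1: Averaged projections.}
For $j\ge1$ and $x\in D_{110}$ let
\[
r_j:=2^{-j-6},\qquad a_j(x):=r_j^{-d}\int_{D(x,16r_j)}|\bA|,\qquad m(x):=\sup_{j\ge1}a_j(x).
\]
The volume bounds of Lemma \ref{lem:local} allow us to use H\"older's inequality and the Hardy--Littlewood maximal theorem, which give
\begin{equation}\label{eq:aj}
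r_ja_j\lesssim\eps,\qquad\|m\|_{d;D_{110}}\lesssim\eps.
\end{equation}
Let $\{x_{j,k}\}_k$ be a maximal $r_j$-separated subset of $D_{110}$. The balls $D(x_{j,k},2r_j)$ have bounded overlap, so there is a smooth partition of unity $\{\chi_{j,k}\}_k$ on $D_{110}$ subordinate to them with $|\nG\chi_{j,k}|\lesssim r_j^{-1}$. We average $\bP$ entry by entry and set
\[
\bP_j:=\sum_k\chi_{j,k}\,(\bP)_{x_{j,k},r_j}.
\]
Every ball whose mean contributes to $\bP_j$ or $\bP_{j+1}$ at $x$ lies in $D(x,4r_j)$ and has comparable volume. By \eqref{eq:poincare} with $q=s=1$, the mean of $|\bP-(\bP)_{x,4r_j}|$ over $D(x,4r_j)$ is at most $Cr_ja_j(x)$. In particular $(\bP)_{x,4r_j}$ lies within $Cr_ja_j(x)$ of $\Gr$. Using also $\sum_k\nG\chi_{j,k}=0$, we get
\[
|\bP_j(x)-(\bP)_{x,4r_j}|+|\bP_{j+1}(x)-(\bP)_{x,4r_j}|+r_j|\nM\bP_j(x)|\lesssim r_ja_j(x).
\]
By \eqref{eq:aj}, $\bP_j$ takes values within $C\eps$ of $\Gr$. For $\eps_0$ small we may compose it with the nearest-point projection onto $\Gr$. Since $a_{j+1}\le2^da_j$, this gives smooth maps $\bQ_j:D_{110}\to\Gr$ with
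\begin{equation}\label{eq:Qj}
|\bQ_{j+1}-\bQ_j|\lesssim r_ja_j,\qquad|\nM\bQ_j|+|\nM\bQ_{j+1}|\lesssim a_j,\qquad j\ge1.
\end{equation}
Let $\bQ_0$ be the constant $\bQ_1(x_0)$. As $|\nM\bQ_1|\lesssim\eps$, we have $|\bQ_1-\bQ_0|\lesssim\eps$ on $D_{110}$. Since $\bP$ is uniformly continuous on $D_{200}$, we may fix $J$ so large that $|\bQ_J-\bP|\le\eps$ on $D_{110}$; if $\eps=0$, then $\bP$ is constant and any $J$ will do. We now redefine $\bQ_{J+1}:=\bP$.

\textbf{Step 2: Transport across scales.}
Consecutive members of $\bQ_0,\dots,\bQ_{J+1}$ differ by at most $C\eps$, so Lemma \ref{lem:rotation} (rotation between nearby planes) applies to them. Let $\bE_0$ be a constant matrix whose columns are an orthonormal basis of the range of $\bQ_0$, and define
\[
\bU_j:=\bU(\bQ_j,\bQ_{j+1}),\qquad\bE_{j+1}:=\bU_j\bE_j,\qquad0\le j\le J.
\]
By induction, $\bE_j^T\bE_j=\bI$ and $\bE_j\bE_j^T=\bQ_j$. The fields $\omega_j:=\bE_j^T\nM\bE_j$ satisfy $\omega_0=0$ and
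\[
\omega_{j+1}-\omega_j=\bE_j^T\,\bQ_j\bU_j^T(\nM\bU_j)\bQ_j\,\bE_j.
\]
Hence \eqref{eq:rotation} gives $|\omega_{j+1}-\omega_j|\lesssim|\bQ_{j+1}-\bQ_j|\,(|\nM\bQ_j|+|\nM\bQ_{j+1}|)$. We sum over $j$, using \eqref{eq:Qj} for $1\le j<J$:
\[
|\omega_{J+1}|\lesssim\eps^2+\sum_{j\ge1}r_ja_j^2+\eps(m+|\bA|).
\]
By \eqref{eq:aj}, $r_ja_j^2\lesssim\min\{r_jm^2,\eps^2/r_j\}$. Splitting the sum according to whether $r_jm\le\eps$ leaves two geometric series, each bounded by $C\eps m$. The frame $\bE:=\bE_{J+1}$ has $\nG\bE=\bE\,\omega_{J+1}$, and so
\[
|\nG\bE|\lesssim\eps\,(\eps+m+|\bA|).
\]
We conclude by \eqref{eq:aj} and the bound $|D_{110}|\le C$ of Lemma \ref{lem:chain} (chaining).
\end{proof}

\section{A Helmholtz--Weyl decomposition with bounded remainder}\label{sec:helmholtz}

We will decompose a tangent field in each chart and then glue the potentials. This requires choosing their additive constants consistently, although nothing is known yet about the topology of $D_{100}$. The ambient space provides the choice: all the local potentials are close to a single linear function $\bc\cdot\bX$.

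Throughout this section $\bv$ is a smooth tangent field on $D_{110}$ for which
\[
\delta:=\|\nG\bv\|_{d;D_{110}}+\eps^2\|\bv\|_{\infty;D_{110}}<\infty.
\]

\begin{lemma}[comparison with a constant vector]\label{lem:constant}
Assume \eqref{H}. There is $\bc\in\R^N$ such that $\|\bv-\bP\bc\|_{2d;D_{102}}\lesssim\delta$.
\end{lemma}

\begin{proof}
Let $\delta_1:=\|\nG\bv\|_{d;D_{110}}+\eps\|\bv\|_{\infty;D_{110}}$, and note that $\eps\delta_1\le\delta$. By \eqref{eq:gauss}, $\|\nM\bv\|_{d;D_{110}}\le\delta_1$. We take $\bc:=\overline\bv$ and apply \eqref{eq:poincare-large} to the components of $\bv$ and $\bP$:
\begin{equation}\label{eq:first-order}
\|\bv-\bc\|_{3d;D_{103}}\lesssim\delta_1,\qquad\|\bP-\overline\bP\|_{3d;D_{103}}\lesssim\eps.
\end{equation}
The tangent field $\bw:=\bv-\bP\bc=\bP(\bv-\bc)$ obeys a better estimate. Both $|\bw|$ and $|\bc-\bP\bc|$ are at most $|\bv-\bc|$, so \eqref{eq:gauss} and \eqref{eq:linear} yield
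\[
|\nM\bw|\le|\nG\bv|+2|\bA||\bv-\bc|.
\]
H\"older's inequality and \eqref{eq:first-order} then give $\|\nM\bw\|_{3d/4;D_{103}}\lesssim\delta+\eps\delta_1\lesssim\delta$. Since $\bv-\bc$ has mean zero on $D_{1/4}$, the mean $\overline\bw$ equals the mean of $(\bP-\overline\bP)(\bv-\bc)$ over that ball. Thus $|\overline\bw|\lesssim\eps\delta_1\le\delta$. The assertion follows from \eqref{eq:poincare-large} with $q=\frac{3d}4$ and $s=2d$.
\end{proof}

\begin{proposition}[endpoint Helmholtz--Weyl decomposition on $\G$]\label{prop:helmholtz}
Assume \eqref{H}. There is a smooth function $\phi$ on $D_{100}$ such that
\[
\|\bv-\nG\phi\|_{\infty;D_{100}}+\|\nG^2\phi\|_{d;D_{100}}\lesssim\delta.
\]
\end{proposition}

\begin{proof}
Let $\{x_k\}$ be a maximal $\frac1{16}$-separated subset of $D_{100}$. It has at most $C$ points, by Lemmas \ref{lem:local} and \ref{lem:chain}. Let $F_k$ be a $1$-chart at $x_k$, and let $U_k:=F_k^{-1}(\BB_{1/4})\subset D_{101}$.

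\textbf{Step 1: Local potentials.}
Let $\alpha_k$ be the one-form dual to $\bv$, written in the coordinates $F_k$. It is smooth on $\BB_{1/2}$ by \eqref{eq:inclusions}. The exterior derivative commutes with changes of coordinates, and on $\G$ it is given by the skew-symmetric part of $\nG\bv$. Hence $\|\dd\alpha_k\|_{d;\BB_{1/2}}\lesssim\delta$. Lemma \ref{lem:flat} (flat decomposition) provides a smooth function $\psi_k$ such that $\beta_k:=\alpha_k-\dd\psi_k$ satisfies
\[
\|\beta_k\|_{\infty;\BB_{1/4}}+\|\nabla\beta_k\|_{d;\BB_{1/4}}\lesssim\delta.
\]
Let $\phi_k:=\psi_k\circ F_k$. On $U_k$ we have $\bv-\nG\phi_k=\sum_i(\beta_{k,i}\circ F_k)\,\nG F_k^i$. The covariant gradient of the right-hand side is bounded by $C(|\nabla\beta_k|\circ F_k+\delta|\nG^2F_k|)$. Definition \ref{def:chart} therefore gives
\begin{equation}\label{eq:local-potential}
\|\bv-\nG\phi_k\|_{\infty;U_k}+\|\nG^2\phi_k\|_{d;U_k}\lesssim\delta.
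\end{equation}

\textbf{Step 2: Additive constants.}
Let $\bc$ be given by Lemma \ref{lem:constant}. By \eqref{eq:linear},
\[
\nG(\phi_k-\bc\cdot\bX)=(\nG\phi_k-\bv)+(\bv-\bP\bc),
\]
and this field has norm at most $C\delta$ in $L^{2d}(U_k)$. By Morrey's inequality on $\BB_{1/4}$, we may add a constant to $\phi_k$ so that $|\phi_k-\bc\cdot\bX|\lesssim\delta$ on $U_k$. Since $\bc$ does not depend on $k$, this and \eqref{eq:local-potential} imply
\begin{equation}\label{eq:overlap}
|\phi_k-\phi_l|+|\nG(\phi_k-\phi_l)|\lesssim\delta\qquad\text{on }U_k\cap U_l.
\end{equation}

\textbf{Step 3: Gluing.}
Fix a nonnegative $\eta\in C_c^\infty(\BB_{1/4})$ with $\eta=1$ on $\BB_{1/8}$, and extend $\eta_k:=\eta\circ F_k$ by zero. Then $\eta_k=1$ on $D(x_k,\frac1{16})$, so $\sum_k\eta_k\ge1$ on $D_{100}$. By Definition \ref{def:chart}, the functions $\chi_k:=\eta_k/\sum_l\eta_l$ satisfy
\[
\|\nG\chi_k\|_{\infty;D_{100}}+\|\nG^2\chi_k\|_{d;D_{100}}\le C.
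\]
Let $\phi:=\sum_k\chi_k\phi_k$. On $U_l\cap D_{100}$ we have $\phi-\phi_l=\sum_k\chi_k(\phi_k-\phi_l)$. By the product rule, \eqref{eq:local-potential} and \eqref{eq:overlap}, the gradient of this difference is at most $C\delta$ pointwise, and its Hessian is at most $C\delta$ in $L^d$. We conclude by using \eqref{eq:local-potential} for $\phi_l$ and summing over $l$.
\end{proof}

\section{Bi-Lipschitz parametrizations}\label{sec:param}

\subsection{Self-improvement of charts}\label{sec:improve}

\begin{proposition}[self-improvement]\label{prop:improve}
Assume \eqref{H}. Then $x_0$ has a $10$-chart. Moreover, there is a diffeomorphism $\Phi$ from $\BB:=\BB_{10}$ onto an open set containing $D_5$, with $\Phi(0)=x_0$, that satisfies \eqref{eq:bilip} and \eqref{eq:sobolev}.
\end{proposition}

\begin{proof}
\textbf{Step 1: Coordinates.}
We apply Proposition \ref{prop:helmholtz} to each column of the frame $\bE$ of Proposition \ref{prop:frame}, and normalize the potentials to vanish at $x_0$. This gives a smooth map $F:D_{100}\to\R^d$ with $F(x_0)=0$ and $\|\nG^2F\|_{d;D_{100}}\le\theta$, whose differential has all its singular values in $[1-\theta,1+\theta]$. Here $\theta=C\eps^2$, and we take $\eps_0$ so small that $\theta\le\frac1{10}$.

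\textbf{Step 2: The inverse map.}
For $a\in\BB_{40}$ consider the differential equation $\gamma'=(\dd F)^{-1}a$ with $\gamma(0)=x_0$. Its solution has speed less than $45$. Hence it stays in the relatively compact set $D_{45}$ and exists on $[0,1]$. The map $\Phi(a):=\gamma(1)$ is smooth and satisfies $F\circ\Phi=\mathrm{id}$. It is therefore a diffeomorphism from $\BB_{40}$ onto an open subset of $D_{45}$, and $\dd\Phi=(\dd F)^{-1}$. Since $\BB_{40}$ is convex and almost minimizing paths between points of $D_{45}$ stay in $D_{100}$,
\begin{equation}\label{eq:intrinsic}
(1+\theta)^{-1}|a-b|\le\dist(\Phi(a),\Phi(b))\le(1-\theta)^{-1}|a-b|,\qquad\forall a,b\in\BB_{40}.
\end{equation}
If $\Phi(a)\in D_{20}$, then $|a|\le22$. Thus $D_{20}\cap\Phi(\BB_{40})$ is both open and closed in the connected set $D_{20}$, and so $D_{20}\subset\Phi(\BB_{40})$. It follows from \eqref{eq:intrinsic} that $D_5\subset\Phi(\BB_{10})$ and that the restriction of $F$ to $D_{10}$ is a $10$-chart. The estimates \eqref{eq:sobolev} hold on all of $\BB_{40}$, by Step 1 and \eqref{eq:christoffel}.

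\textbf{Step 3: Euclidean distances.}
It remains to prove the first inequality in \eqref{eq:bilip}. Let $a\ne b$ be points of $\BB_{10}$, let $S$ be the segment between them, and let $\ell:=|a-b|$. Let $\bw$ be the derivative of $f=\bX\circ\Phi$ in the direction $(b-a)/\ell$. Its mean over $S$ is $\bw_S=(f(b)-f(a))/\ell$.

The space $W^{1,d}$ of a $d$-dimensional ball embeds in $L^2$ of a diameter \cite[Theorem 4.12]{AF03}. We use this and the Poincar\'e inequality on $\BB(\frac{a+b}2,\frac\ell2)\subset\BB_{40}$. After rescaling we find
\[
\frac1\ell\int_S|\bw-\bw_S|^2\lesssim\|\nabla^2f\|_{d;\BB_{40}}^2\lesssim\eps^2.
\]
Since $|\bw|^2\ge1-C\eps^2$ pointwise by \eqref{eq:sobolev},
\[
\frac{|f(b)-f(a)|^2}{\ell^2}=\frac1\ell\int_S|\bw|^2-\frac1\ell\int_S|\bw-\bw_S|^2\ge1-C\eps^2.\qedhere
\]
\end{proof}

\subsection{Existence of charts and proof of the parametrization theorem}

We now fix $\eps_0$ as in Proposition \ref{prop:improve}, and so small that $C\eps_0^2\le\frac12$ in \eqref{eq:bilip}. We remove the assumption on charts from \eqref{H} by looking at an almost worst point, as is customary for the harmonic radius \cite{Anderson90}.

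\begin{lemma}[existence of charts]\label{lem:charts}
Suppose that $D_R$ has compact closure and that $\|\bA\|_{d;D_R}\le\eps_0$. Let $t(x):=R-\dist(x_0,x)$. Then every $x\in D_R$ has a $\frac{t(x)}{100}$-chart.
\end{lemma}

\begin{proof}
Let $\varrho(x)$ be the supremum of the radii $r$ for which $x$ has an $r$-chart. Normal coordinates show that $\varrho$ has a positive lower bound on each compact set. Hence $\mu:=\inf_{D_R}\varrho/t$ is positive, and it suffices to prove that $\mu>\frac1{100}$.

Suppose that $\mu\le\frac1{100}$. Choose $x\in D_R$ with $\varrho(x)<2\mu t(x)$, and let $\lambda:=\mu t(x)/4$. Then $200\lambda\le t(x)/2$. Every $y\in D(x,200\lambda)$ thus lies in $D_R$ and satisfies $\varrho(y)\ge\mu t(x)/2>\lambda$. After dilation by $1/\lambda$, hypothesis \eqref{H} holds with base point $x$. Proposition \ref{prop:improve} (self-improvement) gives $\varrho(x)\ge10\lambda=\frac52\mu t(x)$, a contradiction.
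\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
(i) By Lemma \ref{lem:charts}, every point of $D_{R/2}$ has an $\frac R{400}$-chart. Hence \eqref{H} holds after dilation by $400/R$. We apply Proposition \ref{prop:improve} and scale back.

(ii) Since $\G$ is complete, (i) applies for every $R$ and gives maps $\Phi_R:\BB_{R/40}\to\G$. By the Arzel\`a--Ascoli theorem, they converge locally uniformly along a sequence $R\to\infty$ to a map $\Phi:\R^d\to\G$ that satisfies \eqref{eq:bilip}. For each $y\in\G$ the points $\Phi_R^{-1}(y)$ are defined and bounded for large $R$, so $\Phi$ is onto. Then \eqref{eq:bilip} shows that $\Phi$ is a homeomorphism and that $\bX$ is a proper embedding. The maps $\bX\circ\Phi_R$ converge weakly in $W^{2,d}_{\rm loc}$ and strongly in $W^{1,d}_{\rm loc}$, so \eqref{eq:sobolev} follows by lower semicontinuity.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:graphs}]
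The function $u$ is continuous, and its mollifications $u_k$ converge to it locally uniformly. The graph $\G_k$ of $u_k$ is complete. With $W:=(1+|\nabla u_k|^2)^{1/2}$, its volume element is $W\,\dd x$ and $|\bA|\le|\nabla^2u_k|/W$. Hence $\|\bA\|_{d;\G_k}\le\eps$. Theorem \ref{thm:main}(ii) gives parametrizations $f_k$ of $\G_k$, which we normalize by $f_k(0)=(0,u_k(0))$. As in the previous proof, a subsequence converges to a parametrization of the graph of $u$ with the same bounds.

For the local assertion, let $x\in\Omega$ and let $r>0$ be small. Let $L$ be the affine function for which $u-L$ and its gradient have mean zero on $\BB(x,2r)$. Let $\zeta$ be a standard cutoff, equal to $1$ on $\BB(x,r)$ and supported in $\BB(x,2r)$. The function $\widetilde u:=L+\zeta(u-L)$ agrees with $u$ near $x$, and the Poincar\'e inequality gives $\|\nabla^2\widetilde u\|_{d;\R^d}\lesssim\|\nabla^2u\|_{d;\BB(x,2r)}$. The right-hand side tends to $0$ with $r$, so the first assertion applies to $\widetilde u$.
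\end{proof}

\section{Nearly umbilical hypersurfaces}\label{sec:umbilic}

In this section $N=d+1$ and $\G$ is closed and orientable. The Codazzi equations give $\dv_\G\bB^\circ=\frac{d-1}d\nG H$. In weak form,
\begin{equation}\label{eq:codazzi}
\int_\G\bB^\circ:\nG\bv-\frac{d-1}d\int_\G H\,\dv_\G\bv=0\qquad\text{for all smooth tangent fields }\bv.
\end{equation}
This has the form of the momentum equation of the tangent Stokes system of \cite{BNS25}, with $H$ in the role of the pressure. As there, the pressure is controlled through an inf-sup condition for $\dv_\G$. The charts of Lemma \ref{lem:charts} make the inf-sup constant independent of $\G$.

\begin{lemma}[pressure estimate]\label{lem:pressure}
Let $p\in(\frac d{d-1},\infty)$. If $x$ has a $1$-chart, then there is a constant $c_x$ such that
\[
\|H-c_x\|_{p;D(x,1/4)}\lesssim\|\bB^\circ\|_{p;D(x,1)}.
\]
\end{lemma}

\begin{proof}
We use the chart $F$ to identify $U:=F^{-1}(\BB_{1/2})\supset D(x,\frac14)$ with $\BB_{1/2}$. Let $J:=\sqrt{\det g}$ and $q:=\frac p{p-1}\in(1,d)$. Let $h\in C_c^\infty(U)$ have zero integral over $\G$. Bogovski\u{\i}'s theorem \cite[\S III.3]{Galdi11} provides $w\in C_c^\infty(\BB_{1/2};\R^d)$ with Euclidean divergence $Jh$ and $\|\nabla w\|_q\lesssim\|h\|_q$.

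The tangent field $\bv:=J^{-1}\sum_iw^i\partial_i$ satisfies $\dv_\G\bv=h$. By \eqref{eq:christoffel}, $|\nG\bv|\lesssim|\nabla w|+|\nG^2F||w|$. Since $q<d$, the H\"older and Sobolev inequalities give
\[
\|\nG\bv\|_{q;U}\lesssim\|\nabla w\|_q+\|\nG^2F\|_{d;U}\,\|w\|_{\frac{dq}{d-q}}\lesssim\|h\|_{q;U}.
\]
Hence \eqref{eq:codazzi} yields $|\int_UHh|\lesssim\|\bB^\circ\|_{p;U}\|h\|_{q;U}$, and the assertion follows by duality.
\end{proof}

The next lemma is a Morse-theoretic count in the manner of Chern and Lashof \cite{CL57}; see also Shiohama and Xu \cite{SX94}.

\begin{lemma}[total curvature]\label{lem:total}
We have $\|\bB\|_{d;\G}\lesssim1+\|\bB^\circ\|_{d;\G}$.
\end{lemma}

\begin{proof}
Let $\G_+$ be the set where $\bB$ is definite. For a.e.~unit vector $\be$ the function $\be\cdot\bX$ is Morse. Since $\G$ is connected, the number of its local minima exceeds the number of its critical points of index one by at most $1$. The former lie in $\G_+$ and the latter do not. Integrating over $\be$ and applying the area formula to the Gauss map gives
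\[
\int_{\G_+}|\det\bB|\le|\mathbb S^d|+2\int_{\G\setminus\G_+}|\det\bB|.
\]
At a point where $|H|>2d|\bB^\circ|$, the operator $\bB$ is definite and $|\bB|^d\lesssim|\det\bB|$. At all other points, which include $\G\setminus\G_+$, we have $|\bB|\lesssim|\bB^\circ|$. The assertion follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:umbilic}]
Let $\sigma:=\|\bB^\circ\|_{d;\G}$, and let $\eps_1=\eps_1(d)\le1$ be fixed below. If $\sigma>\eps_1$, then Lemma \ref{lem:total} gives \eqref{eq:umbilic} for $p=d$ with $\lambda=0$. We may thus assume $\sigma\le\eps_1$.

\textbf{Step 1: Choice of scale.}
Let $M(r):=\sup_x\|\bB\|_{d;D(x,r)}$. This tends to $0$ as $r\to0$. It exceeds $\eps_0$ for large $r$, by Theorem \ref{thm:main}(ii) and the compactness of $\G$. Both sides of \eqref{eq:umbilic} scale in the same way, so after a dilation we may assume that $M(100)\le\eps_0<M(200)$. By Lemma \ref{lem:charts}, every point of $\G$ has a $1$-chart. We choose $x_0$ with $\|\bB\|_{d;D_{200}}>\eps_0$. By Lemmas \ref{lem:pressure} and \ref{lem:chain}, for each $p\in(\frac d{d-1},\infty)$ there is $\lambda_p\in\R$ such that
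\begin{equation}\label{eq:umbilic-ball}
\|\bB-\lambda_p\bP\|_{p;D_R}\le C(d,p,R)\,\|\bB^\circ\|_{p;\G},\qquad\forall R\ge1.
\end{equation}
It remains to show that $\G=D_R$ for some $R=R(d)$.

\textbf{Step 2: Diameter bound.}
Since $d\ge3$, we may take $p=d$ in \eqref{eq:umbilic-ball}. Given $R\ge200$, we choose $\eps_1$ so small that the right-hand side is at most $\eps_0/2$. The choice of $x_0$ and the bound $|D_{200}|\le C$ then give $|\lambda_d|\ge c_1$, where $c_1=c_1(d)>0$ does not depend on $R$.

If $\G\ne D_R$, then $D_R$ contains at least $R/4$ disjoint unit balls, centered along a minimizing geodesic. Hence $|D_R|\gtrsim R$, and
\[
\|\bB\|_{d;D_R}\ge c_1|D_R|^{1/d}-\eps_0/2\ge c_2(d)R^{1/d}-1.
\]
For $R=R(d)$ large this contradicts Lemma \ref{lem:total}. We fix this $R$, and with it $\eps_1$, to conclude the proof.
\end{proof}

\section{Quasiconformal Jacobians}\label{sec:jacobian}

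The metric $e^{2u}|\dd x|^2$ comes with the orthonormal coframe $e^u\dd x^i$, and \eqref{eq:qc} is the analogue of Proposition \ref{prop:helmholtz} for this coframe. Since $u$ may have less than one derivative, Lemma \ref{lem:flat} does not apply. We prove instead the dual statement, a bound for circulations. It is a weighted version of an inequality of Bourgain, Brezis and Mironescu \cite{BBM04}. The idea of cutting a closed curve into loops with linear growth of length is taken from Hernandez and Spector \cite{HS24}.

In this section constants depend on $d$ and $p$, $\dd s$ is Euclidean arc length, and $(u)_{x,r}$ is the mean of $u$ over $\BB(x,r)$.

\begin{proposition}[weighted circulation]\label{prop:circulation}
There is $\eps_2>0$ such that, if $u$ is smooth and $[u]_p\le\eps$ for some $\eps\in(0,\eps_2]$, then every closed polygonal curve $\gamma$ in $\R^d$ satisfies
\begin{equation}\label{eq:circulation}
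\Big|\int_\gamma e^u\,\dd x\Big|\le C\eps\int_\gamma e^u\,\dd s.
\end{equation}
\end{proposition}

\begin{proof}
Let $Z$ be the convex hull of $\gamma$. Choose $h>0$ such that $|u(x)-u(y)|\le\eps$ whenever $x\in Z$ and $|x-y|\le h$.

\textbf{Step 1: Regular loops.}
Let $\gamma_1\subset Z$ be a closed polygonal curve of length $\ell\ge h$ whose arc length measure $\mu$ satisfies
\begin{equation}\label{eq:regular}
\mu(\BB(x,r))\le6r,\qquad\forall x\in\R^d,\ r\ge h.
\end{equation}
Let $c:=(u)_{x_*,\ell}$ for some $x_*\in\gamma_1$. We claim that
\begin{equation}\label{eq:trace}
\int|e^{u-c}-1|\,\dd\mu\lesssim\eps\ell.
\end{equation}
Let $r_j:=2^{-j}\ell$, and let $J\ge0$ be the last index with $r_J\ge h$. For $0\le j\le J$ define
\[
b_j(x):=\Big(\int_{\BB(x,2r_j)}\int_{\BB(x,2r_j)}\frac{|u(y)-u(z)|^p}{|y-z|^{2d}}\,\dd y\,\dd z\Big)^{1/p}\le\eps.
\]
Fubini's theorem and \eqref{eq:regular} give $\int b_j^p\,\dd\mu\le12r_j\eps^p$. By H\"older's inequality, $\int b_j\,\dd\mu\lesssim2^{-j/p}\eps\ell$.

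For $x\in\gamma_1$ we have $|c-(u)_{x,r_0}|\lesssim b_0(x)$ and $|(u)_{x,r_j}-(u)_{x,r_{j+1}}|\lesssim b_j(x)$. Also $|(u)_{x,r_{J+1}}-u(x)|\le\eps$ by the choice of $h$. Therefore $|u-c|\le S_{J+1}$ on $\gamma_1$, where
\[
S_j:=\eps+C_1\sum_{i<j}b_i\le\eps(1+C_1j)
\]
and $C_1=C_1(d,p)$. Since $e^{S_{j+1}}-e^{S_j}\le C_1b_je^{S_{j+1}}$, we obtain
\[
\int|e^{u-c}-1|\,\dd\mu\le\int(e^{S_{J+1}}-1)\,\dd\mu\lesssim\eps\ell+\eps\ell\sum_{j\ge0}2^{-j/p}e^{C_1\eps j}.
\]
The series is bounded if $\eps_2$ is small, and \eqref{eq:trace} follows.

\textbf{Step 2: Removing a regular loop.}
Suppose that $\gamma$ has length at least $h$, and parametrize it by arc length on a compact interval. Consider the subarcs of length at least $h$ whose chord is at most half their length. The whole curve is such an arc, so by compactness there is a shortest one. Call it $\sigma$, let $L$ be its length, and let $\tau$ be its chord. Let $\gamma_1$ be $\sigma$ followed by $\tau$ reversed, and let $\gamma_2$ be $\gamma$ with $\sigma$ replaced by $\tau$. Both are closed polygonal curves in $Z$.

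By minimality and continuity, every subarc of $\sigma$ longer than $h$ has length at most twice its chord. We apply this to the subarc between the first and last visits of $\sigma$ to a closed ball of radius $r\ge h$, and find that its length is at most $4r$. The segment $\tau$ has length at most $2r$ in that ball. Hence $\gamma_1$ satisfies \eqref{eq:regular}, and its length lies in $[L,\frac32L]$.

Since $\int_{\gamma_1}\dd x=0$, estimate \eqref{eq:trace} gives, for $\eps_2$ small,
\[
\Big|\int_{\gamma_1}e^{u-c}\,\dd x\Big|\le C\eps L,\qquad\int_\sigma e^{u-c}\,\dd s-\int_\tau e^{u-c}\,\dd s\ge\frac L2-C\eps L\ge\frac L4.
\]
Multiplying by $e^c$, we arrive at
\begin{equation}\label{eq:surgery}
\Big|\int_\gamma e^u\,\dd x-\int_{\gamma_2}e^u\,\dd x\Big|\le4C\eps\Big(\int_\gamma e^u\,\dd s-\int_{\gamma_2}e^u\,\dd s\Big).
\end{equation}

\textbf{Step 3: Iteration.}
The curve $\gamma_2$ is shorter than $\gamma$ by at least $h/2$. We repeat Step 2 with the same $Z$ and $h$ until, after finitely many steps, the remaining curve is shorter than $h$. On that curve $u$ stays within $\eps$ of a constant, so it satisfies \eqref{eq:circulation}. Adding the inequalities \eqref{eq:surgery}, whose right-hand sides telescope, proves \eqref{eq:circulation} for $\gamma$.
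\end{proof}

We use two classical facts \cite[\S\S17, 21, 37]{Vaisala71}. A quasiconformal embedding of $\R^d$ into $\R^d$ is onto, and a nonconstant locally uniform limit of $K$-quasiconformal homeomorphisms of $\R^d$ is again such a homeomorphism.

\begin{proof}[Proof of Theorem \ref{thm:jacobian}]
We may assume that $\eps:=[u]_p$ is positive, since otherwise $u$ is constant.

\textbf{Step 1: Smooth weights.}
Suppose first that $u$ is smooth with $[u]_p\le\eps$, and let $\delta:=C\eps$ be the constant in \eqref{eq:circulation}. For $1\le i\le d$ define
\[
f^i(x):=\inf_\gamma\Big(\int_\gamma e^u\,\dd x^i+\delta\int_\gamma e^u\,\dd s\Big),
\]
where $\gamma$ runs over the polygonal curves from $0$ to $x$. Closing $\gamma$ with a segment and using \eqref{eq:circulation} shows that $f^i(x)$ is finite and that $f^i(0)=0$. Appending the segment $[x,y]$ to $\gamma$, and then exchanging the roles of $x$ and $y$, gives
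\[
\Big|f^i(y)-f^i(x)-\int_{[x,y]}e^u\,\dd x^i\Big|\le\delta\int_{[x,y]}e^u\,\dd s.
\]
If $w(x,y)>0$ denotes the mean of $e^u$ over $[x,y]$, this implies
\[
|f(y)-f(x)-w(x,y)(y-x)|\le\sqrt d\,\delta\,w(x,y)\,|y-x|.
\]
For $\eps_2$ small, $f$ is therefore locally Lipschitz and injective, and $|\nabla f-e^u\bI|\le C\eps e^u$ a.e. In particular, $f$ is a $(1+C\eps)$-quasiconformal homeomorphism of $\R^d$.

\textbf{Step 2: Small seminorm.}
The mollifications $u_k$ of $u$ satisfy $[u_k]_p\le\eps$. Let $f_k$ be the maps given by Step 1. The BMO seminorm of $u_k$ is at most $C\eps$, and $u_k\to u$ in $L^1_{\rm loc}$ and a.e. For $\eps_2$ small, the John--Nirenberg inequality shows that $e^{u_k}$ is bounded in $L^{2d}_{\rm loc}$. Hence $e^{u_k}\to e^u$ in $L^d_{\rm loc}$, and a subsequence of $f_k$ converges to a map $f$, locally uniformly and weakly in $W^{1,2d}_{\rm loc}$. The pointwise bound passes to the limit by convexity, which gives \eqref{eq:qc}. In particular $f$ is not constant, so it is a $(1+C\eps)$-quasiconformal homeomorphism.

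\textbf{Step 3: Arbitrary size.}
By the Sobolev embeddings, the norm or seminorm of each of the three spaces in the statement controls $[\,\cdot\,]_p$ for some $p\in(d,\infty)$. Moreover, $C_c^\infty(\R^d)$ is dense in each of them. Given $K>1$, we may thus choose $\varphi\in C_c^\infty(\R^d)$ with $[u-\varphi]_p$ so small that Step 2, applied to $u-\varphi$, yields a $K$-quasiconformal homeomorphism $f$ with
\[
\tfrac12e^{d(u-\varphi)}\le\det\nabla f\le2e^{d(u-\varphi)}\qquad\text{a.e.}
\]
Since $\varphi$ is bounded, the proof is complete.
\end{proof}

\appendix

\section{The endpoint decomposition in a flat ball}

We quote two results.
\begin{enumerate}
\item[(a)] (Iwaniec and Lutoborski \cite[\S4]{IL93}.) Let $\BB\subset\R^d$ be a ball and $1<p<\infty$. For each one-form $\alpha$ that is smooth on $\overline\BB$ there is a one-form $\xi\in W^{1,p}(\BB)$ with $\dd\xi=\dd\alpha$ and $\|\xi\|_{W^{1,p}(\BB)}\le C(\BB,p)\|\dd\alpha\|_{p;\BB}$.
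\item[(b)] (Bourgain and Brezis \cite[Theorem 5]{BB07}.) Let $d\ge2$ and $\mathbb T^d=\R^d/\mathbb Z^d$. For each one-form $\xi\in W^{1,d}(\mathbb T^d)$ there is a one-form $\zeta\in W^{1,d}\cap L^\infty(\mathbb T^d)$ with $\dd\zeta=\dd\xi$ and $\|\zeta\|_\infty+\|\nabla\zeta\|_d\le C(d)\|\dd\xi\|_d$.
\end{enumerate}

\begin{lemma}[flat decomposition]\label{lem:flat}
For each smooth one-form $\alpha$ on $\BB_{1/2}$ there is a smooth function $\psi$ on $\BB_{1/4}$ such that
\[
\|\alpha-\dd\psi\|_{\infty;\BB_{1/4}}+\|\nabla(\alpha-\dd\psi)\|_{d;\BB_{1/4}}\lesssim\|\dd\alpha\|_{d;\BB_{1/3}}.
\]
\end{lemma}

\begin{proof}
Let $\kappa:=\|\dd\alpha\|_{d;\BB_{1/3}}$. If $\kappa=0$, then $\alpha$ is exact on $\BB_{1/3}$, so we assume $\kappa>0$. We take $\xi$ from (a) with $\BB=\BB_{1/3}$ and $p=d$, and extend it to $\mathbb T^d$ with comparable $W^{1,d}$ norm. Then (b) gives $\zeta$ with $\|\zeta\|_\infty+\|\nabla\zeta\|_d\lesssim\kappa$ such that $\alpha-\zeta$ is closed on $\BB_{1/3}$. Thus $\alpha-\zeta=\dd\psi_0$ there for some function $\psi_0$.

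Let $\rho_t$ be a standard mollifier with $t<\frac1{12}$, and let $\psi:=\rho_t*\psi_0$. On $\BB_{1/4}$,
\[
\alpha-\dd\psi=(\alpha-\rho_t*\alpha)+\rho_t*\zeta.
\]
The second term obeys the same bounds as $\zeta$. The first has $C^1$ norm at most $\kappa$ once $t$ is small.
\end{proof}

\section{Rotations between nearby planes}

The map below is the classical transformation between two nearby projections \cite[\S I.4.6]{Kato66}.

\begin{lemma}[rotation between nearby planes]\label{lem:rotation}
There are $\eta=\eta(d,N)>0$ and a smooth map $\bU$, defined on the pairs $(\bQ,\bQ')\in\Gr\times\Gr$ with $|\bQ-\bQ'|<\eta$ and with values in the orthogonal group of $\R^N$, such that $\bU\bQ=\bQ'\bU$. For any two smooth $\Gr$-valued fields with $|\bQ-\bQ'|<\eta$, the field $\bU=\bU(\bQ,\bQ')$ satisfies
\begin{equation}\label{eq:rotation}
|\bQ\,\bU^T(\nM\bU)\,\bQ|\lesssim|\bQ-\bQ'|\,\big(|\nM\bQ|+|\nM\bQ'|\big).
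\end{equation}
\end{lemma}

\begin{proof}
Let $\bW:=\bQ'\bQ+(\bI-\bQ')(\bI-\bQ)$. Then $\bW\bQ=\bQ'\bW$, so $\bW^T\bW$ commutes with $\bQ$. Also $\bW=\bI$ on the diagonal of $\Gr\times\Gr$. Near the diagonal, $\bU:=\bW(\bW^T\bW)^{-1/2}$ is therefore smooth and orthogonal, and $\bU\bQ=\bQ'\bU$.

Differentiating $\bQ^2=\bQ$ shows that every tangent vector $\mathbf T$ to $\Gr$ at $\bQ$ satisfies $\bQ\mathbf T\bQ=0$. At a point $(\bQ,\bQ)$, the derivative of $\bW$ in an arbitrary direction $(\mathbf T,\mathbf T')$ is
\[
\dot\bW=\mathbf T'(2\bQ-\bI)+(2\bQ-\bI)\mathbf T,
\]
and that of $\bU$ is $\dot\bU=\frac12(\dot\bW-\dot\bW^T)$. Hence $\bQ\dot\bU\bQ=0$. In other words, the smooth matrix-valued one-form $\bQ\,\bU^T(\dd\bU)\,\bQ$ vanishes in all directions at each point of the diagonal. Since the diagonal is compact, the norm of this form is at most $C|\bQ-\bQ'|$ near it, which gives \eqref{eq:rotation}.
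\end{proof}

\end{document}
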